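\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\glone}{\mathrm{gl}_1}
\newcommand{\pic}{\mathrm{pic}}
\newcommand{\spic}{\mathrm{spic}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\cre}{\mathrm{cr}}

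\title{Strict units of complex cobordism and other Thom spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the strict units and the strict Picard spectrum of the complex cobordism spectrum $\MU$, at every prime and integrally. After $p$-completion the only strict units are the Teichm\"uller representatives, and $\MU$ has a unique periodic form as a graded $\E_\infty$-algebra. The computation rests on a formula for the strict units of any $\E_\infty$ Thom spectrum whose base has even polynomial cohomology. The formula also covers $\mathrm{MSU}$, $\mathrm{MSp}$, $\MU\langle 6\rangle$ and, at odd primes, $\mathrm{MString}$.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Background and Main Results}

The symmetric groups act trivially on the powers of a unit in an ordinary commutative ring. For a unit in an $\E_\infty$-ring $R$, a coherent trivialization of these actions is extra structure, namely a map of spectra $\Z\to\glone R$. The same is true of invertible modules. This leads to the spectrum of \emph{strict units} and its delooping, the \emph{strict Picard spectrum}:
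\[\G_m(R)=\tau_{\geq0}\map(\Z,\glone R),\qquad \spic(R)=\tau_{\geq0}\map(\Z,\pic R).\]
These connective $\Z$-modules govern the adjunction of roots to $R$ \cite{Lawson}, the $\E_\infty$ twists of $R$-cohomology by ordinary cohomology classes, and the graded periodic forms of $R$.

They are known for few rings. The case of algebraically closed Lubin--Tate theories was announced by Hopkins and Lurie and proved by Burklund, Schlank and Yuan \cite{BSY}. Carmeli treated the sphere \cite{Carmeli}, after partial results of Fung \cite{Fung}. Carmeli, Nikolaus and Yuan treated spherical group rings of finitely generated abelian groups \cite{CNY}. Recently Li and Luecke treated topological modular forms \cite{LL}. These arguments exploit finite chromatic height, or the fact that the Tate-valued Frobenius of the $p$-complete sphere is an equivalence. Complex cobordism has neither property, and to our knowledge its strict units have not been computed.

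We carry out that computation here. Write $R_p$ for the $p$-completion of $R$, and $A[n]$ for the Eilenberg--Mac\,Lane spectrum with the group $A$ in degree $n$.

\begin{introthm}\label{ThmA}
For every prime $p$,
\[\spic(\MU_p)\simeq 2\Z\oplus\F_p^\times[1],\qquad\text{and so}\qquad \G_m(\MU_p)\simeq\F_p^\times.\]
Integrally,
\begin{align*}
\spic(\MU)&\simeq(2\Z\oplus\widehat\Z)\oplus\bigoplus_{k\geq1}\big(\pi_{2k}\MU\otimes\widehat\Z/\Z\big)[2k],\\
\G_m(\MU)&\simeq\bigoplus_{k\geq1}\big(\pi_{2k}\MU\otimes\widehat\Z/\Z\big)[2k-1].
\end{align*}
The summand $2\Z$ records the degree of the underlying invertible module.
\end{introthm}

The $p$-complete strict units come from a general formula. For a spectrum $T$ put $T^\st=\map(\Z,T)$, without passing to a connective cover.

\begin{introthm}\label{ThmB}
Let $Y$ be a simply connected spectrum of finite type such that $H^*(\Omega^\infty Y;\F_p)$ is a polynomial algebra on classes of even degree. Let $Mf$ be the Thom spectrum of any map $f\colon Y\to\Sigma\glone\Sph$. Then
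\[\G_m(Mf_p)\simeq\F_p^\times\oplus\tau_{\geq0}\big(Y_p^\st\oplus\Sigma^{-1}Y_p^\st\big).\]
In particular $\pi_j\G_m(R_p)$ is given by the following table, and vanishes for $j>3$.
\[
\begin{array}{l|c|cccc}
R&\text{primes}&j=0&j=1&j=2&j=3\\ \hline
\MU,\ \mathrm{MSp}&\text{all}&\F_p^\times&0&0&0\\
\mathrm{MSU}&\text{all}&\F_p^\times\oplus\Z_p&\Z_p&0&0\\
\MU\langle6\rangle&\text{all}&\F_p^\times\oplus\Z_p&\Z_p&\Z_p&\Z_p\\
\mathrm{MSO}&\text{odd}&\F_p^\times&0&0&0\\
\mathrm{MString}&\text{odd}&\F_p^\times&0&\Z_p&\Z_p
\end{array}
\]
\end{introthm}

The answer does not depend on $f$. The last row should be compared with the formula $\G_m(\mathrm{TMF}_p)\simeq\F_p^\times\oplus\Z_p^{N_p}[2]\oplus\Z_p^{N_p}[3]$ of \cite{LL} for odd $p$, where $N_p$ counts Galois orbits of supersingular elliptic curves.

Hahn and Yuan showed that periodic complex cobordism carries inequivalent $\E_\infty$-structures \cite{HY}. Theorem \ref{ThmA} settles the graded version of the uniqueness question. Call a symmetric monoidal functor $\Z\to\mathrm{Mod}_R$ a \emph{periodic form} of $R$ if its value at $1$ is equivalent to $\Sigma^2R$. The Thom spectrum $\mathrm{MUP}$, graded by the components of $\Z\times BU$, is a periodic form of $\MU$.

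\begin{introcor}\label{CorC}
Every periodic form of $\MU_p$ is equivalent to the one obtained from $\mathrm{MUP}$. The equivalence classes of periodic forms of $\MU$ form a torsor under $\widehat\Z$. For $A$ a finitely generated abelian group and $n\geq2$, every $\E_\infty$-map $K(A,n)\to B\mathrm{GL}_1(\MU_p)$ is null.
\end{introcor}

\subsection{Proof Strategy and Organization}

The plan resembles that of \cite{LL}. There, fracture squares reduce the problem to complete local pieces, which are handled by two devices. One is descent from a ring with residue field $\Fpb$, where Frobenius fixed points turn one copy of $\Z_p$ into two copies in adjacent degrees. The other is a comparison of the units with the additive spectrum, in which an Artin--Schreier operator appears on homotopy groups. The chromatic tower of $\MU$ does not terminate, so we apply similar devices to the whole ring at once.

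Section \ref{sec2} collects known facts. One of them replaces chromatic fracture: a connective spectrum with even homology has no $p$-adic strict elements. In Section \ref{sec3} we compare the units of a group ring over the spherical Witt vectors of $\Fpb$ with its additive spectrum. This step is a spectrum-level version of the exact sequences attached to the integral $p$-adic logarithm by Coleman \cite{Coleman} and Oliver \cite[Chapter 6]{Oliver}. It is also close in spirit to the Artin--Schreier theory for $\delta$-rings in \cite[\S2]{CNY}. We prove it in full as a tool and claim no priority for it.

The main step is Section \ref{sec4}. A Thom spectrum is a geometric realization of group rings, but one face map in this resolution need not respect the comparison of Section \ref{sec3}. We show that in homology the error lowers word length. It follows that the units of the Thom spectrum, modulo those of the sphere and a tautological copy of $Y$, have even homology. Section \ref{sec5} descends to $\F_p$ and proves Theorem \ref{ThmB}. Section \ref{sec6} combines the primes.

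\section{Facts about strict units and Thom spectra}\label{sec2}

Fix a prime $p$. Homology and cohomology have coefficients in $\F_p$ unless others are shown. A spectrum is \emph{$c$-connective} if its homotopy vanishes below degree $c$. We write $\glone R'/\glone R$ for the cofiber of the map induced by a ring map $R\to R'$.

The fiber sequence $\Sigma\glone R\to\pic R\to\Pic(R)$ gives $\pi_j\spic(R)=\pi_{j-1}(\glone R)^\st$ for $j\geq1$, and an exact sequence
\begin{equation}\label{eq:pic}
0\to\pi_{-1}(\glone R)^\st\to\pi_0\spic(R)\to\Pic(R).
\end{equation}
If $R$ is connective with $\pi_0R=\Z$ or $\Z_p$, then $\Pic(R)=\Z$, generated by $\Sigma R$ \cite[\S2.4]{MS}. A $\Z$-module spectrum is determined up to equivalence by its homotopy groups, so it is these that we compute.

\begin{thm}[Carmeli \cite{Carmeli}]\label{thm:sphere}
There is an equivalence $\spic(\Sph_p)\simeq\F_p^\times[1]$.
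\end{thm}

The spectrum $\glone\Sph_p$ is the sum of $\F_p^\times$ and a $p$-complete spectrum. So the theorem says that $\pi_0(\glone\Sph_p)^\st$ is the group of Teichm\"uller representatives, that $\pi_j(\glone\Sph_p)^\st=0$ for $j\geq1$ and for $j=-1$, and that $\Sigma^n\Sph_p$ admits no strict structure when $n\neq0$.

Let $W=W(\Fpb)$, with Frobenius $\sigma$, and let $\Sph_W$ be its ring of spherical Witt vectors \cite[Example 5.2.7]{Ell2}. This is a connective $p$-complete $\E_\infty$-ring on which $\sigma$ acts. As a spectrum it is the $p$-completion of a sum of copies of $\Sph$, and $\pi_*(T\otimes\Sph_W)=\pi_*T\otimes W$ for every spectrum $T$. Artin--Schreier theory gives an exact sequence of torsion-free groups
\begin{equation}\label{eq:AS}
0\to\Z_p\to W\xrightarrow{1-\sigma}W\to0.
\end{equation}

For a connective $\E_\infty$-ring $R$, the functor $\glone$ from connective $\E_\infty$-$R$-algebras to connective spectra under $\glone R$ has a left adjoint $\Th_R$. It sends $\glone R\oplus T$ to the group ring $R[\Omega^\infty T]$. Given $f\colon Y\to\Sigma\glone\Sph$, it sends the cofiber of $\Sigma^{-1}Y\to\glone\Sph\to\glone R$ to $Mf\otimes R$ \cite{ABGHR}. The unit of the adjunction therefore gives a map
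\[\iota\colon Y\to\glone(Mf\otimes R)/\glone R,\]
natural in $R$. Its composite with the connecting map to $\Sigma\glone R$ is $f$, up to sign.

\begin{defn}
A spectrum $Y$ is \emph{polynomial at $p$} if it is $2$-connective, has finitely generated homotopy groups, and $H^*(\Omega^\infty Y)$ is a polynomial algebra on classes of even degree.
\end{defn}

\begin{example}\label{ex:poly}
The spectra $bu$, $bsu$ and $bsp$ are polynomial at every prime, and $bso$ is polynomial at odd primes. Wilson showed that $\Omega^\infty\Sigma^{2i}BP\langle1\rangle$ has even polynomial cohomology for $1\leq i\leq p+1$ \cite{Wilson}. The spectrum $bu\langle6\rangle$ splits $p$-locally as $\bigoplus_{i=3}^{p+1}\Sigma^{2i}BP\langle1\rangle$, and for odd $p$ the summands with $i$ even make up $bstring$. So $bu\langle6\rangle$ is polynomial at every prime, and $bstring$ at odd primes.
\end{example}

\begin{lem}\label{lem:loops}
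If $Y$ is polynomial at $p$, then the Hopf algebra $H_*(\Omega^\infty\Sigma^{-1}Y)$ is an exterior algebra on primitive classes of odd degree.
\end{lem}
\begin{proof}
The Eilenberg--Moore spectral sequence of the path fibration over $\Omega^\infty Y$ collapses. So $H^*(\Omega^\infty\Sigma^{-1}Y)$ has as a basis the square-free products of the suspensions of the polynomial generators. These suspensions are primitive and of odd degree. Their squares vanish: for odd $p$ this is graded commutativity, and for $p=2$ the square of the suspension of $y$ is the suspension of $\mathrm{Sq}^{|y|-1}y$, which is zero for degree reasons. Now dualize.
\end{proof}

The last fact is a standard consequence of Ravenel's theorem that $BP$ is harmonic, that is, local with respect to $\bigoplus_{0\leq n<\infty}K(n)$ \cite[Theorem 4.2]{Ravenel}. We give the argument because our spectra will not be of finite type.

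\begin{lem}\label{lem:even}
If $N$ is connective and $H_*N$ is concentrated in even degrees, then $N_p^\st=0$.
\end{lem}
\begin{proof}
Since $N_p^\st$ is $p$-complete, it is enough to show that $(N/p)^\st=0$. The class $\mathcal K$ of spectra $T$ with $T^\st=0$ is closed under shifts, limits and retracts. It contains $\MU/p$, because $(\MU/p)^\st$ is a shift of $\map(\F_p,\MU_{(p)})$, the spectrum $\MU_{(p)}$ is a product of shifts of $BP$, and $\F_p$ is acyclic for every $K(n)$ with $n<\infty$.

As $N$ is connective, $N/p$ is the totalization of $\MU^{\otimes\bullet+1}\otimes N/p$. Each term has the form $\MU/p\otimes N'$ with $N'$ connective and $H_*N'$ even. The quotient $\MU/p$ is a homotopy associative ring spectrum \cite[Chapter V]{EKMM}. The Atiyah--Hirzebruch spectral sequence for $(\MU/p)_*N'$ is even, so it collapses, and $\MU/p\otimes N'\simeq\bigoplus_i\Sigma^{d_i}\MU/p$ with all $d_i\geq0$.

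Since $\pi_*\MU/p$ is finite in each degree, the homotopy of $\prod_i\Sigma^{d_i}\MU/p$ is the free $\pi_*\MU/p$-module on the graded vector space $\prod_i\F_p[d_i]$. Extending the standard basis of $\bigoplus_i\F_p[d_i]$ to a basis of this space exhibits the sum as a retract of the product. So every term of the totalization lies in $\mathcal K$.
\end{proof}

\section{$\glone\Sph_W[\Omega^\infty T]$}\label{sec3}

For a $1$-connective spectrum $T$, put
\[\Phi(T)=\glone\Sph_W[\Omega^\infty T]/\glone\Sph_W.\]
The augmentation identifies $\Phi(T)$ with the fiber of $\glone\Sph_W[\Omega^\infty T]\to\glone\Sph_W$. Subtracting $1$ gives a natural equivalence of pointed spaces
\begin{equation}\label{eq:spaces}
\Omega^\infty\Phi(T)\simeq\Omega^\infty(\Sph_W\otimes\Sigma^\infty\Omega^\infty T).
\end{equation}
There is a tautological map of spectra $T\to\Phi(T)$, given on infinite loop spaces by $x\mapsto[x]$.

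Choose a set $B\subset\Fpb$ such that $\{1\}\sqcup B$ is a basis of $\Fpb$ over $\F_p$. The map $a\mapsto a-a^p$ induces an isomorphism $\Fpb/\F_p\to\Fpb$, so the elements $b-b^p$ for $b\in B$ also form a basis of $\Fpb$.

\begin{prop}\label{prop:group}
The tautological map extends to a map
\[\alpha\colon T\oplus\bigoplus_{b\in B}\Sigma^\infty\Omega^\infty T\longrightarrow\Phi(T),\]
natural in the $1$-connective spectrum $T$, which is an equivalence modulo $p$.
\end{prop}

\subsection{Construction of the map}

Let $e=\sum_jw_jg^j\in W[g]$ be a polynomial with $e(1)=1$. Choose points of $\Omega^\infty\Sph_W$ representing the $w_j$. The formula $x\mapsto\sum_jw_j[jx]$ defines a map of spaces $\Omega^\infty T\to\Omega^\infty\Sph_W[\Omega^\infty T]$, natural in $T$. It lands in the component of $1$, since $\Omega^\infty T$ is connected. It is therefore adjoint to a map $\Sigma^\infty_+\Omega^\infty T\to\glone\Sph_W[\Omega^\infty T]$. Dividing both sides by their values at $T=0$ gives a natural map
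\[\alpha_e\colon\Sigma^\infty\Omega^\infty T\to\Phi(T).\]
Its effect is controlled by the logarithmic derivatives of $e$. Let $\partial=g\,\frac{d}{dg}$, acting on $W[[g-1]]$, and put
\[c_m(e)=\partial^{m-1}(\partial e/e)\big|_{g=1}\in W\qquad(m\geq1).\]
Equivalently, $\log e(\exp t)=\sum_{m\geq1}c_m(e)\,t^m/m!$ in $W[1/p][[t]]$.

\begin{lem}\label{lem:poly}
For every $a\in\Fpb$ there is a polynomial $e_a\in W[g]$ with $e_a(1)=1$ such that, modulo $p$,
\[c_1(e_a)\equiv a\qquad\text{and}\qquad c_m(e_a)\equiv a-a^p\quad\text{for all }m\geq2.\]
\end{lem}
\begin{proof}
Take $e=1+\sum_{j=1}^{p-1}a_j(g-1)^j$ with $a_j\in W$. For $j\leq p-1$, the element $c_j(e)$ is $j!\,a_j$ plus an integral polynomial in $a_1,\dots,a_{j-1}$. So we can choose the $a_j$ to satisfy the congruences for $m\leq p-1$.

Now work modulo $p$, and put $\lambda=\partial e/e$. The derivations $\partial^p$ and $\partial$ agree on $g$, so they are equal. The operator $\partial+\lambda$ is conjugate to $\partial$ by multiplication by $e$, so it too is equal to its $p$-th power. Jacobson's formula $(\partial+\lambda)^p=\partial^p+\lambda^p+\partial^{p-1}(\lambda)$ then gives $\partial^{p-1}(\lambda)=\lambda-\lambda^p$. Setting $g=1$ yields $c_p\equiv a-a^p$. Finally, $\partial^p=\partial$ gives $c_{m+p-1}\equiv c_m$ for $m\geq2$.
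\end{proof}

We define $\alpha$ to be $\alpha_{e_b}$ on the summand indexed by $b$.

\subsection{The Taylor tower}

We use Goodwillie calculus for functors defined on $1$-connective spectra \cite{Goodwillie}, \cite[\S6.1]{HA}. Write $P_m$ for the $m$-excisive approximation, $D_m$ for the $m$-th layer, and $\cre_m$ for the $m$-th cross effect. We need three standard facts.
\begin{enumerate}
\item The functor $\Sigma^\infty\Omega^\infty$ has layers $(T^{\otimes m})_{h\Sigma_m}$, and its tower converges on $1$-connective spectra \cite{AK}. So for $c$-connective $T$, with $c\geq1$, the fiber of its map to $P_m$ is $c(m+1)$-connective.
\item Composition with $\Omega^\infty$ commutes with $P_m$. It is an equivalence from $m$-homogeneous functors with values in spectra to those with values in pointed spaces \cite[Corollary 6.1.2.9]{HA}.
\item An $m$-homogeneous functor $F$ with values in spectra satisfies $F(T)\simeq\cre_mF(T,\dots,T)_{h\Sigma_m}$, naturally in $F$.
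\end{enumerate}

\begin{lem}\label{lem:tower}
We have $D_m\Phi(T)\simeq\Sph_W\otimes(T^{\otimes m})_{h\Sigma_m}$. For $c$-connective $T$, the fiber of $\Phi(T)\to P_m\Phi(T)$ is $c(m+1)$-connective.
\end{lem}
\begin{proof}
Both statements hold for $\Sph_W\otimes\Sigma^\infty\Omega^\infty$ by (1). The first statement for $\Phi$ follows from \eqref{eq:spaces} and (2). In particular $P_m\Phi(T)$ is $1$-connective, as is $\Phi(T)$. The second statement can therefore be checked after applying $\Omega^\infty$, where it again follows from \eqref{eq:spaces} and (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:group}]
The source of $\alpha$ satisfies the same connectivity estimate as $\Phi$. So it suffices to show that each $D_m\alpha$ is an equivalence modulo $p$. By (3), this can be checked on $m$-th cross effects. Those of the layers preserve colimits in each variable, so we may evaluate them at $(\Sph^2,\dots,\Sph^2)$.

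There, both sides are $2m$-connective and have mod $p$ homology only in degree $2m$. So we need only show that the map is bijective on $\pi_{2m}/p$. For $F$ the source or the target of $\alpha$, the natural maps
\[\cre_mF\to\cre_mP_mF\leftarrow\cre_mD_mF\]
are isomorphisms on $\pi_{2m}$ at $(\Sph^2,\dots,\Sph^2)$. This follows from the connectivity estimate with $c=2$, and from $\cre_mP_{m-1}F=0$. We may thus work with $\pi_{2m}\cre_mF$.

Put $X=(\Omega^\infty\Sph^2)^m$ and $K=(S^2)^m$, and let $x\colon K\to X$ be the product of the bottom cells. The group $\pi_{2m}\cre_m(\Sigma^\infty\Omega^\infty)$ is $\Z$, generated by the top cell in the stable splitting of $K$. By \eqref{eq:spaces}, the group $\pi_{2m}\cre_m\Phi$ is $W\cdot y_1\cdots y_m$, where $y_i\in\pi_2\Sph_W[X]$ is the bottom class of the $i$-th factor. We claim that $\alpha_e$ sends the generator to $c_m(e)\,y_1\cdots y_m$.

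Let $\epsilon_i$ be the degree $2$ stable cohomotopy class of the $i$-th factor of $K$, and put $t_i=y_i\epsilon_i\in\pi_0(\Sph_W[X]^K)$. Then $t_i^2=0$ and $[x]=\prod_i(1+t_i)$. The composite $\alpha_e\circ x$ is represented by the unit $e([x])$. The component of a cohomology class of $K$ on the top cell is the alternating sum of its pullbacks along the $2^m$ coordinate projections $K\to K$. In multiplicative notation, this component is
\[\prod_{J\subset\{1,\dots,m\}}e\Big(\prod_{i\in J}(1+t_i)\Big)^{(-1)^{m-|J|}}.\]
We may evaluate this expression in the torsion-free ring $W[t_1,\dots,t_m]/(t_i^2)$, where we can take logarithms after inverting $p$. The logarithm is
\[\sum_J(-1)^{m-|J|}\sum_{r\geq1}\frac{c_r(e)}{r!}\Big(\sum_{i\in J}t_i\Big)^r=c_m(e)\,t_1\cdots t_m.\]
So the component is $1+c_m(e)\,t_1\cdots t_m$, which proves the claim.

The summand $T$ contributes only for $m=1$, where it sends the generator to $y_1$. By Lemma \ref{lem:poly}, the standard basis of $\pi_{2m}/p$ of the source is therefore sent to $\{1\}\sqcup B\subset\Fpb$ if $m=1$, and to $\{b-b^p\}_{b\in B}$ if $m\geq2$. Both are bases of $\Fpb$.
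\end{proof}

\section{$\glone(Mf\otimes\Sph_W)$}\label{sec4}

In this section $Y$ is polynomial at $p$ and $f\colon Y\to\Sigma\glone\Sph$ is any map.

\begin{thm}\label{thm:even}
The cofiber $N$ of the map $\iota\colon Y\to\glone(Mf\otimes\Sph_W)/\glone\Sph_W$ has mod $p$ homology concentrated in even degrees.
\end{thm}

\subsection{A resolution by group rings}

Put $G=\Sigma^{-1}Y$, and let $\chi\colon G\to\glone\Sph_W$ be the map determined by $f$. Write $\Th=\Th_{\Sph_W}$. For a connective spectrum $U$ under $\glone\Sph_W$, define
\[C(U)=\mathrm{cofib}\big(U\to\glone\Th(U)\big).\]
Then $N=C(\mathrm{cofib}\,\chi)$.

For a $1$-connective spectrum $T$, put $U(T)=\glone\Sph_W\oplus T$. Then $C(U(T))$ is the cofiber of the tautological map $T\to\Phi(T)$. Let $V$ be the $\F_p$-vector space with basis $B$, placed in degree $0$. Proposition \ref{prop:group} gives an isomorphism
\begin{equation}\label{eq:hom}
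H_*C(U(T))\cong V\otimes\widetilde H_*(\Omega^\infty T),
\end{equation}
natural for maps of spectra $T\to T'$. We will also need the maps under $\glone\Sph_W$
\[\tau_T\colon U(G\oplus T)\to U(T),\qquad(s,x,t)\mapsto(s+\chi(x),t).\]
They are natural in $T$, and $\tau_T$ restricts to the identity on $U(T)$. They are not in general induced by maps $G\oplus T\to T$, so \eqref{eq:hom} does not describe their effect.

Let $U_\bullet$ be the two-sided bar construction of the diagram $\glone\Sph_W\xleftarrow{\chi}G\to0$. It is a simplicial spectrum under $\glone\Sph_W$ with $U_q=U(G^q)$ and realization $\mathrm{cofib}\,\chi$. Its face map $d_0$ is $\tau_{G^{q-1}}$. Its other face maps are induced by those of the ordinary bar construction on $G$.

\begin{lem}\label{lem:real}
The natural map $|C(U_\bullet)|\to N$ is an equivalence.
\end{lem}
\begin{proof}
The left adjoint $\Th$ preserves the realization, so it remains to see that $\glone$ preserves the realization of $\Th(U_\bullet)$. The rings $\Th(U_q)=\Sph_W[\Omega^\infty G^q]$ are connective with $\pi_0=W$, and all structure maps are the identity on $\pi_0$. Realizations of $\E_\infty$-rings are computed on underlying spectra. On connective spectra, $\Omega^\infty$ is conservative and preserves realizations \cite[Proposition 1.4.3.9]{HA}. The claim follows on restricting to the components indexed by $W^\times$.
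\end{proof}

\subsection{The twisted face map}

By Lemma \ref{lem:loops}, we have $H_*(\Omega^\infty G)=\Lambda(Q)$, where $Q$ consists of primitive classes of odd degree. Hence $H_*(\Omega^\infty G^r)=\Lambda(Q^{\oplus r})$. We grade this algebra by \emph{word length}, so that $Q^{\oplus r}$ has length one. A map $G^r\to G^s$ given by an integer matrix acts by the same matrix on primitives, so it preserves word length.

Using \eqref{eq:hom} and the K\"unneth formula, regard $\tau_{G^r}$ as inducing a map
\[\tau_*\colon V\otimes\overline{\Lambda(Q)\otimes\Lambda(Q^{\oplus r})}\to V\otimes\overline{\Lambda(Q^{\oplus r})},\]
where the bars denote augmentation ideals.

\begin{lem}\label{lem:length}
Let $v\in V$, and let $x\in\Lambda(Q^{\oplus r})$ have word length $\ell$.
\begin{enumerate}
\item If $\ell\geq1$, then $\tau_*(v\otimes1\otimes x)=v\otimes x$.
\item If $a\in\overline{\Lambda(Q)}$, then $\tau_*(v\otimes a\otimes x)$ lies in $V\otimes\Lambda^{\leq\ell}(Q^{\oplus r})$.
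\end{enumerate}
\end{lem}
\begin{proof}
Part (1) holds because $\tau_T$ restricts to the identity on $U(T)$.

For (2), put $T=G^r$. For $J\subset\{0,\dots,\ell\}$, let $\Delta_J\colon T\to T^{\ell+1}$ be the map whose coordinates in $J$ are the identity and whose other coordinates are zero. Consider
\[\nabla=\sum_J(-1)^{\ell+1-|J|}(\Delta_J)_*\colon H_*(\Omega^\infty T)\to H_*(\Omega^\infty T)^{\otimes\ell+1}.\]
This is the iterated coproduct, followed by the projection to the augmentation ideal in each factor. It preserves total word length. It vanishes on words of length at most $\ell$, since such a word cannot supply a letter to each of $\ell+1$ factors. It is injective on words of length $j>\ell$. Indeed, applying further reduced coproducts gives the antisymmetrization map $\Lambda^j(Q^{\oplus r})\to(Q^{\oplus r})^{\otimes j}$, which is injective in every characteristic. So the kernel of $\nabla$ is exactly $\Lambda^{\leq\ell}(Q^{\oplus r})$.

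Both $\tau_T$ and \eqref{eq:hom} are natural for each of the maps $\Delta_J$. Therefore
\[(1\otimes\nabla)\,\tau_*(v\otimes a\otimes x)=(\tau_{T^{\ell+1}})_*(v\otimes a\otimes\nabla x)=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:even}]
By Lemma \ref{lem:real} and \eqref{eq:hom}, there is a convergent spectral sequence
\[E^1_{q,t}=V\otimes\widetilde H_t(\Omega^\infty G^q)\Longrightarrow H_{q+t}N,\qquad d^1=\sum_i(-1)^i(d_i)_*.\]
Give $E^1$ the increasing filtration by total word length. In each degree $t$ this filtration is finite. The faces $d_i$ with $i\geq1$ preserve word length, and agree with the faces of the bar complex of $\Lambda(Q)$.

By Lemma \ref{lem:length}, the face $d_0$ sends $v\otimes1\otimes x$ to $v\otimes x$, and it strictly lowers the filtration of $v\otimes a\otimes x$ when $a$ has positive length. On the associated graded, $d_0$ is therefore given by the augmentation of the first factor.

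So the associated graded complex is the tensor product of $V$ with the ordinary bar complex of $\Lambda(Q)$, with its part of internal degree zero removed. The homology of the bar complex is $\mathrm{Tor}^{\Lambda(Q)}(\F_p,\F_p)$. This is a divided power algebra on classes of bidegree $(1,t)$ with $t$ odd, so it is concentrated in even total degree. The same is then true of $E^2$, and hence of $H_*N$.
\end{proof}

\section{$\G_m(Mf_p)$}\label{sec5}

\subsection{Descent to $\F_p$}

\begin{thm}\label{thm:fiber}
Let $Y$ be polynomial at $p$, and let $f\colon Y\to\Sigma\glone\Sph$ be any map. There is a fiber sequence
\[(\glone\Sph_p)^\st\to(\glone Mf_p)^\st\to Y_p^\st\oplus\Sigma^{-1}Y_p^\st.\]
On the summand $Y_p^\st$, the connecting map is induced by $f$, up to sign.
\end{thm}
\begin{proof}
Put $\Psi=\glone Mf_p/\glone\Sph_p$ and $\Psi_W=\glone(Mf\otimes\Sph_W)/\glone\Sph_W$. The map $\Sph\to Mf$ is an isomorphism on $\pi_0$, so both cofibers can be formed using $\tau_{\geq1}\glone$ in place of $\glone$.

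Let $R$ be $\Sph$ or $Mf$. Its homotopy groups are finitely generated, so the groups $\pi_j\glone(R\otimes\Sph_W)=\pi_jR\otimes W$, for $j\geq1$, are $p$-complete. By \eqref{eq:AS}, the map $1-\sigma$ is surjective on them, with kernel $\pi_jR_p$. Hence $\Psi_W$ is $p$-complete, and $\Psi\simeq\Psi_W^{h\Z}$, where $\Z$ acts through $\sigma$.

The map $\iota\colon Y_p\to\Psi_W$ factors through $\Psi$, so it is equivariant for the trivial action on $Y_p$. Its cofiber is $N_p$. By Theorem \ref{thm:even} and Lemma \ref{lem:even}, it induces an equivalence $Y_p^\st\simeq\Psi_W^\st$. Taking fixed points gives
\[\Psi^\st\simeq(Y_p^\st)^{h\Z}\simeq Y_p^\st\oplus\Sigma^{-1}Y_p^\st,\]
and the inclusion of the first summand is induced by $\iota\colon Y_p\to\Psi$. Now apply $(-)^\st$ to the cofiber sequence $\glone\Sph_p\to\glone Mf_p\to\Psi$.
\end{proof}

\subsection{The classical bordism spectra}

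\begin{proof}[Proof of Theorem \ref{ThmB}]
Consider the long exact sequence of Theorem \ref{thm:fiber}. By Theorem \ref{thm:sphere}, the only nonzero homotopy group of $(\glone\Sph_p)^\st$ in degrees $\geq-1$ is $\F_p^\times$, in degree $0$. This group is a summand of $\pi_0\G_m(Mf_p)$, with retraction $\pi_0\G_m(Mf_p)\to\Z_p^\times\to\F_p^\times$. The general formula follows.

By Example \ref{ex:poly}, the formula applies to every row of the table. In each case $Y_p=\tau_{>d}L_p$, where $L$ is one of $KU$, $KO$, $KSp$ and $d\in\{0,2,4\}$. The spectrum $L_p$ is $K(1)$-local and $\Z$ is $K(1)$-acyclic, so $L_p^\st=0$. Therefore
\begin{equation}\label{eq:shift}
\pi_jY_p^\st\cong\pi_{j+1}(\tau_{\leq d}L_p)^\st.
\end{equation}
For $j\geq-1$ the right side depends only on the homotopy of $L_p$ in degrees $0$ to $d$.

We compute it with the Atiyah--Hirzebruch spectral sequence. The cohomology of the spectrum $\Z$ with coefficients in $\Z_p$ is $\Z_p,\,0,\,0,\,\Z_p/2$ in degrees $0,1,2,3$. The last group is generated by $\beta\mathrm{Sq}^2$, which is the first $k$-invariant of $ku$. We list the nonzero groups $\pi_jY_p^\st$ with $j\geq0$.
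\begin{itemize}
\item For $bu$, $bsp$, and $bso$ at odd $p$, we have $d=0$, and there are none.
\item For $bsu$ we have $d=2$, and there is a $\Z_p$ in degree $1$.
\item For $bu\langle6\rangle$ we have $d=4$. The class $\beta\mathrm{Sq}^2$ with coefficients in $\pi_4$ is hit by the $d_3$-differential from $H^0(\Z;\pi_2)$. This leaves one $\Z_p$ in each of degrees $1$ and $3$.
\item For $bstring$ at odd $p$ we have $d=4$ and $\pi_2KO_p=0$. There is a $\Z_p$ in degree $3$.
\end{itemize}
Substituting these groups in the general formula gives the table.
\end{proof}

\subsection{The strict Picard group of $\MU_p$}

\begin{prop}\label{prop:minusone}
We have $\pi_{-1}(\glone\MU_p)^\st=0$.
\end{prop}
\begin{proof}
By \eqref{eq:shift}, we have $\pi_0bu_p^\st=0$ and $\pi_{-1}bu_p^\st=\Z_p$. The latter is generated by the connecting map $\kappa\colon\Z\to\Sigma bu$ of the cofiber sequence $bu\to ku\to\Z$. Theorems \ref{thm:sphere} and \ref{thm:fiber} identify $\pi_{-1}(\glone\MU_p)^\st$ with the kernel of the map
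\[\delta\colon\Z_p\cdot\kappa\to\pi_{-2}(\glone\Sph_p)^\st\]
induced by the $J$-homomorphism $f\colon bu\to\Sigma\glone\Sph_p$.

Since $bu$ is $2$-connective, $f$ lands in the $p$-complete summand of $\Sigma\glone\Sph_p$. So $\delta$ is $\Z_p$-linear. If its kernel were nonzero, it would contain $n\kappa$ for some integer $n>0$.

The $J$-homomorphism extends to a map $ku\to\pic\,\Sph_p$ that sends $1\in\pi_0ku$ to $\Sigma^2\Sph_p$. It thus gives a map of cofiber sequences from $bu\to ku\to\Z$ to $\Sigma\glone\Sph_p\to\pic\,\Sph_p\to\Z$, which is multiplication by $2$ on the last term. So $\delta(n\kappa)$ is, up to sign, the obstruction to lifting $2n\colon\Z\to\Z$ to $\pic\,\Sph_p$. If it vanished, $\Sigma^{2n}\Sph_p$ would admit a strict structure, contrary to Theorem \ref{thm:sphere}.
\end{proof}

\begin{lem}\label{lem:degree}
For $R=\MU$ or $\MU_p$, the image of $\pi_0\spic(R)\to\Pic(R)=\Z$ is $2\Z$.
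\end{lem}
\begin{proof}
The periodic form $\mathrm{MUP}$ shows that $2$ is in the image. Any class in the image is killed by $\eta\in\pi_1\Sph$, since $\pi_1\Z=0$. But $\eta\cdot[\Sigma^nR]=(-1)^n$ in $\pi_1\pic R=(\pi_0R)^\times$, which is nontrivial for odd $n$.
\end{proof}

Theorem \ref{ThmB}, Proposition \ref{prop:minusone}, Lemma \ref{lem:degree} and \eqref{eq:pic} together give $\spic(\MU_p)\simeq2\Z\oplus\F_p^\times[1]$. This is the first assertion of Theorem \ref{ThmA}.

\section{Assembling the primes}\label{sec6}

\subsection{Arithmetic fracture}

\begin{proof}[Proof of the integral part of Theorem \ref{ThmA}]
Let $F$ be the fiber of $\glone\MU\to\prod_p\glone\MU_p$. This map is injective on homotopy groups, so the nonzero homotopy groups of $F$ are
\[\pi_{-1}F=\widehat\Z^\times/\{\pm1\},\qquad\pi_{2k-1}F=\pi_{2k}\MU\otimes\widehat\Z/\Z\quad(k\geq1).\]
The group $\widehat\Z/\Z$ is a rational vector space, and $\Sph\to\Z$ is a rational equivalence. So $(\tau_{\geq1}F)^\st\simeq\tau_{\geq1}F$, and it follows that $\pi_jF^\st\cong\pi_jF$ for all $j\geq-1$.

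By Section \ref{sec5}, the only nonzero homotopy group of $\prod_p(\glone\MU_p)^\st$ in degrees $\geq-1$ is $\prod_p\F_p^\times$, in degree $0$. The long exact sequence therefore gives $\pi_j\G_m(\MU)\cong\pi_jF$ for $j\geq1$, and an exact sequence
\[0\to\pi_0\G_m(\MU)\to\prod_p\F_p^\times\to\widehat\Z^\times/\{\pm1\}\to\pi_{-1}(\glone\MU)^\st\to0.\]
The middle map is given by Teichm\"uller representatives. It is injective, because the $2$-adic coordinate of a family of Teichm\"uller representatives is $1$ and not $-1$. Its cokernel is
\[\Z_2^\times/\{\pm1\}\times\prod_{p\text{ odd}}(1+p\Z_p)\cong\widehat\Z.\]
So $\pi_0\G_m(\MU)=0$. By \eqref{eq:pic} and Lemma \ref{lem:degree}, the group $\pi_0\spic(\MU)$ is an extension of $2\Z$ by $\widehat\Z$, and such an extension splits.
\end{proof}

\subsection{Periodic forms and twists}

\begin{proof}[Proof of Corollary \ref{CorC}]
A symmetric monoidal functor $\Z\to\mathrm{Mod}_R$ is the same as a map of spectra $\Z\to\pic R$. So the equivalence classes of periodic forms of $R$ make up the fiber of $\pi_0\spic(R)\to\Pic(R)$ over $\Sigma^2R$. By Theorem \ref{ThmA}, this fiber is a point for $R=\MU_p$ and a $\widehat\Z$-torsor for $R=\MU$.

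Homotopy classes of $\E_\infty$-maps $K(A,n)\to B\mathrm{GL}_1(\MU_p)$ form the group $\pi_{n-1}\map(A,\glone\MU_p)$. Resolving $A$ by finitely generated free abelian groups shows that this group vanishes when $\pi_{n-1}\G_m(\MU_p)$ and $\pi_n\G_m(\MU_p)$ do. That is the case for $n\geq2$.
\end{proof}

\begin{rem}
The argument does not cover $\mathrm{MSO}$, $\mathrm{MSpin}$ or $\mathrm{MString}$ at the prime $2$, since their bases have cohomology in odd degrees. The resolution of Lemma \ref{lem:real} still exists in those cases, but the parity argument in the proof of Theorem \ref{thm:even} does not apply.
\end{rem}

\end{document}
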